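\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sma}{\wedge}
\newcommand{\lar}{\longrightarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bnu}{\bar{\nu}}

\begin{document}

\title{Fiberwise involutions and the parameters of compact polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is no compact generalized quadrangle with topological parameters $(8,11)$, and we determine all the pairs which occur as parameters of finite-dimensional compact connected generalized polygons. They are, without exception, the multiplicities of isoparametric hypersurfaces with $3$, $4$ or $6$ principal curvatures. The sphere bundles attached to a polygon are not known to be linear. In place of a linear structure we use the involution on the space of pairs of lines through a point. It gives a substitute for the bundle of orthonormal $3$-frames, and in this bundle we find an unstable obstruction to the pair $(8,11)$.
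\end{abstract}

\maketitle

\section{Introduction}
In \cite{Ti59} Tits introduced generalized $g$-gons, a class of incidence geometries which for $g=3$ consists of the projective planes. If such a polygon is compact, connected and of finite dimension, then the set of lines through a point and the set of points on a line are homotopy spheres. Their dimensions $p$ and $q$ are called the topological parameters. Knarr \cite{Kn90} and Kramer \cite{Kr94} showed that the double mapping cylinder of the projections from flags to points and lines is also a homotopy sphere. An isoparametric hypersurface with $g$ principal curvatures decomposes a sphere in the same way, and M\"unzner's calculation \cite{Mu81} then shows that $g$ is $3$, $4$ or $6$.

For isoparametric and Dupin hypersurfaces the possible pairs $(p,q)$ are known. The list was completed by Stolz \cite{St99}, after work of Abresch \cite{Ab83}, Grove and Halperin \cite{GrHa}, Tang \cite{Ta91} and Fang \cite{Fa99}. In that setting the two projections are sphere bundles of vector bundles. For a polygon no vector bundles are available, and the problem of finding the parameters has remained open. Let $\phi(k)$ be the number of integers $0<s\leq k$ with $s\equiv 0,1,2,4 \pmod 8$. Markert \cite{Ma99} carried over part of Stolz's argument, showing that for a quadrangle with $2\leq p<q$ the number $p+q+1$ is divisible by $2^{\phi(k)}$, where $k=\min(q-p,p-1)$. This leaves infinitely many pairs undecided, in addition to $(4,4)$ for both quadrangles and hexagons. We settle all of them.

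\begin{theorem} \label{main}
Let $g\geq 3$ and $1\leq p\leq q$. A finite-dimensional compact connected generalized $g$-gon with topological parameters $p$ and $q$ exists if and only if one of the following holds:
\begin{enumerate}
\item $g=3$ and $p=q\in\{1,2,4,8\}$;
\item $g=4$, and $(p,q)$ is $(2,2)$ or $(4,5)$, or $2^{\phi(p-1)}$ divides $p+q+1$;
\item $g=6$ and $p=q\in\{1,2\}$.
\end{enumerate}
\end{theorem}

The critical pair is $(8,11)$. It follows $(2,2)$ and $(4,5)$ in one of Abresch's exceptional families, and like these it satisfies the identity in stable cohomotopy which we use to treat the general case. To exclude it we use that a projection is a fiber bundle, and not only a fibration. The space of ordered pairs of distinct lines through a point is again a homotopy sphere, and it has a free involution. Equivariant maps from $S^2$ to this space can then play the part of orthonormal $3$-frames. We will see that they retain enough of the homotopy of the Stiefel manifold $V_{9,3}$ to detect an obstruction, namely Toda's element $\bnu_8\nu_{16}\in\pi_{19}(S^8)$. This element is stably trivial.

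A linear sphere bundle has the antipodal involution, so the argument applies to hypersurfaces as well.

\subsection*{Organization}
Section \ref{polygons} collects what we need about compact polygons. We isolate their homotopy theoretic content in the notion of a spherical triple, and we construct the involution. In section \ref{equal} we use Steenrod operations at the primes $3$ and $5$ to dispose of the pair $(4,4)$.

Section \ref{diagonal} is about unequal parameters. We write the obstruction to finding vector fields on $S^{p+q}$ as a product of two classes, one coming from the points and one from the lines. This reduces the problem to the pairs $(8,9)$ and $(8,11)$.

The involution enters in section \ref{exceptional}, where we exclude these two pairs (Theorem \ref{no811}) and finish the proof of Theorem \ref{main}.

\section{Compact polygons} \label{polygons}
We begin with the geometric input. Our references are Kramer's thesis \cite{Kr94} and \cite[Chapter 7]{Kr02}; see also \cite{GrKn} and \cite{Kn90}.

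\subsection*{Polygons and spherical triples}
A generalized $g$-gon consists of a set $P$ of points, a set $L$ of lines and a set $F\subset P\times L$ of flags, such that the incidence graph has diameter $g$ and girth $2g$, and each vertex has at least three neighbors. The polygon is compact if $P$ and $L$ are compact Hausdorff spaces and $F$ is closed. The geometric operations are then continuous. The fibers of $F\to P$ are called pencils and the fibers of $F\to L$ are called point rows. We use the following results.

\begin{theorem}[Grundh\"ofer, Knarr, Kramer; see {\cite[Chapters 2 and 3]{Kr94}}] \label{known}
Consider a compact connected generalized $g$-gon of finite covering dimension, $g\geq 3$.
\begin{enumerate}
\item The spaces $P$, $L$ and $F$, the pencils and the point rows are ENRs, and $F\to P$ and $F\to L$ are locally trivial bundles.
\item There are $p,q\geq 1$ such that the pencils are homotopy equivalent to $S^p$ and the point rows to $S^q$. Removing one element from a pencil or a point row leaves a contractible space. If $p,q\geq 2$ then $P$, $L$ and $F$ are simply connected.
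\item The double mapping cylinder of $P\leftarrow F\to L$ is homotopy equivalent to $S^{N+1}$, where $N=g(p+q)/2$.
\item We have $g\in\{3,4,6\}$. If $g=3$ then $p=q\in\{1,2,4,8\}$, and if $g=6$ then $p=q\in\{1,2,4\}$. If $g=4$ then $p=q\in\{1,2,4\}$, or $1\in\{p,q\}$, or $p+q$ is odd.
\end{enumerate}
\end{theorem}

By interchanging points and lines we can always arrange that $p\leq q$.

\begin{definition}
Let $g\in\{4,6\}$ and $2\leq p\leq q$. A spherical triple of type $(g;p,q)$ is a diagram $P\leftarrow F\to L$ of simply connected spaces, each homotopy equivalent to a finite complex, such that the homotopy fibers of $F\to P$ and $F\to L$ are $S^p$ and $S^q$ and the double mapping cylinder is homotopy equivalent to $S^{N+1}$, where $N=g(p+q)/2$.
\end{definition}

\subsection*{Involutions}
The triple of a quadrangle has one more piece of structure.

\begin{definition}
A spherical triple admits an involution if there is a locally trivial bundle of $\Z/2$-spaces $F'\to P$, whose fiber is an ENR with a free action, and a weak equivalence $F'\to F$ over $P$.
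\end{definition}

\begin{lemma} \label{involution}
The spherical triple of a finite-dimensional compact connected quadrangle with $2\leq p\leq q$ admits an involution.
\end{lemma}

\begin{proof}
Let $F'$ be the space of $(x,l_1,l_2)$, where $l_1$ and $l_2$ are distinct lines through $x$. The involution interchanges the two lines, and $F'\to F$ forgets $l_2$. Write $L_x$ for the pencil at $x$. The first projection from $L_x\times L_x$ minus the diagonal to $L_x$ has contractible fibers, so it is enough to show that it is locally trivial.

If $x$ and $z$ are not collinear, the perspectivity $L_x\to L_z$ sends $l$ to the unique line through $z$ which meets $l$. It is a homeomorphism and depends continuously on $x$ and $z$. Fix $l_0\in L_x$. Choose a line $h$ which does not meet $l_0$, and two points $u\neq w$ on $h$ which are not collinear with $x$. For $l$ near $l_0$ let $l'\neq h$ be the line through $u$ which meets $l$, and choose continuously a point $z(l)$ on $l'$ different from $u$ and from $l\cap l'$. Then $z(l)$ is collinear with neither $x$ nor $w$, and the composite $L_x\to L_{z(l)}\to L_w$ sends $l$ to $h$. These homeomorphisms give a local trivialization.
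\end{proof}

\subsection*{Cohomology}
The following calculation goes back to M\"unzner \cite{Mu81}. From now on we write $n=p+q$.

\begin{lemma} \label{cohomology}
In a spherical triple the integral cohomology groups are free, and $P$ and $L$ have Poincar\'e polynomials
\begin{equation}
(1+T^q)\frac{1-T^N}{1-T^n} \qquad\text{and}\qquad (1+T^p)\frac{1-T^N}{1-T^n}.
\end{equation}
Both $H^*(P)$ and $H^*(L)$ are subrings of $H^*(F)$, and $H^i(F)=H^i(P)\oplus H^i(L)$ for $0<i<N$. If $a\in H^p(L)$ and $b\in H^q(P)$ are generators, then $H^*(F)$ is free over $H^*(P)$ on $1,a$ and free over $H^*(L)$ on $1,b$.
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence gives the direct sum decomposition, and shows that $H^*(P)$ and $H^*(L)$ inject in degrees $\leq N$. Hence both Euler classes vanish and the Gysin sequences are short exact. This gives injectivity in all degrees. Over any field the Poincar\'e polynomials then satisfy
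\[
f_F=(1+T^p)f_P=(1+T^q)f_L=f_P+f_L-1+T^N.
\]
The solution is as stated. It does not depend on the field, so there is no torsion. Since $a$ generates $H^p(F)/H^p(P)$, it restricts to a generator on the fiber $S^p$, and similarly for $b$. The last claim is now the Leray--Hirsch theorem.
\end{proof}

\section{Equal parameters} \label{equal}
By Theorem \ref{known}, the only pair of equal parameters we have to exclude is $(4,4)$.

\subsection*{The ring structure}
Suppose we have a spherical triple of type $(g;4,4)$. We first recover M\"unzner's description of its cohomology ring. Define $\partial_P(u+u'a)=u'$ for $u,u'\in H^*(P)$ and $\partial_L(u+u'b)=u'$ for $u,u'\in H^*(L)$. By Lemma \ref{cohomology} there are generators $x_i\in H^{4i}(P)$ and $y_i\in H^{4i}(L)$, $0\leq i<g$, with $x_0=y_0=1$, $\partial_Lx_i=y_{i-1}$ and $\partial_Py_i=x_{i-1}$. In particular $x_1=b$ and $y_1=a$. Define integers by
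\[
bx_{i-1}=c_ix_i,\qquad ay_{i-1}=d_iy_i\qquad (0<i<g),
\]
and put $c_0=d_0=c_g=d_g=0$, $A=d_2$ and $B=c_2$. Applying $\partial_P$ and $\partial_L$ shows that
\begin{equation} \label{mixed}
ax_{i-1}=y_i+d_{i-1}x_i,\qquad by_{i-1}=x_i+c_{i-1}y_i\qquad (0<i<g).
\end{equation}

\begin{lemma} \label{ring}
We have $AB=g/2$. The sequence $c_1,\ldots,c_{g-1}$ is $1,B,1$ if $g=4$ and $1,B,2,B,1$ if $g=6$. The same holds for the $d_i$ with $A$ in place of $B$.
\end{lemma}

\begin{proof}
We have $b^2=Bab-By_2$. It follows that $\partial_L(bu)=u+(Ba-b)\partial_Lu$ for all $u\in H^*(F)$, and that
\[
\tau(u)=u-(2b-Ba)\partial_Lu
\]
is a ring automorphism, namely the one which fixes $H^*(L)$ and sends $b$ to $Ba-b$. Taking $u=x_i$ in the first formula and using (\ref{mixed}) gives $c_{i+1}=Bd_i-c_{i-1}$ for $0<i<g$. By symmetry $d_{i+1}=Ac_i-d_{i-1}$. Thus $c_3=AB-1$ and $c_4=B(AB-2)$, and if $g=6$ then
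\[
c_5=(AB)^2-3AB+1,\qquad c_6=B(AB-1)(AB-3).
\]
Since $c_g=d_g=0$, the lemma holds unless $A=B=0$, or $g=6$ and $AB=1$.

In these two cases put $h=2$ and $h=3$, respectively. Then $h$ is a proper divisor of $g$, $c_h=d_h=0$, $c_{h-1}=d_{h-1}$, and $c_i=\pm1$ whenever $h\nmid i$. By (\ref{mixed}) the class $z=by_{h-1}$ equals $\pm ax_{h-1}$, so $z^2=\pm(bx_{h-1})(ay_{h-1})=0$. Also $\tau(x_h)=x_h-2z$. Let $j$ be maximal with $x_h^j\neq0$. Then
\[
0=\tau(x_h^{j+1})=-2(j+1)x_h^jz=\pm2(j+1)\,ab^{h-1}x_h^j.
\]
But $x_h^j$ is a nonzero multiple of $x_{hj}$, and $b^{h-1}x_{hj}=\pm x_{hj+h-1}\neq0$ because $hj\leq g-h$. This is a contradiction.
\end{proof}

\subsection*{Steenrod operations}
Now we work modulo the prime $g-1$.

\begin{proposition} \label{no44}
There is no spherical triple of type $(4;4,4)$ or $(6;4,4)$.
\end{proposition}

\begin{proof}
Put $e=g/2$. For degree reasons $\cP^1a=\kappa y_e$ and $\cP^1b=\lambda x_e$ for some $\kappa$ and $\lambda$. Applying $\cP^1$ to the relation $Ba^2-ABab+Ab^2=0$ we get
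\[
\kappa B(2a-Ab)y_e+\lambda A(2b-Ba)x_e=0.
\]
By (\ref{mixed}) and Lemma \ref{ring} we have $(2a-Ab)y_e=-Ax_{e+1}$ and $(2b-Ba)x_e=-By_{e+1}$. Since $AB$ is a unit and $e+1<g$, it follows that $\kappa=\lambda=0$. Hence $b^{g-1}=\cP^2b=\frac12\cP^1\cP^1b=0$. On the other hand $b^{g-1}=c_1\cdots c_{g-1}x_{g-1}$, and each $c_i$ is a unit.
\end{proof}

\section{The equivariant diagonal} \label{diagonal}
In this section we fix a spherical triple of type $(4;p,q)$ with $p<q$ and $n=p+q$ odd. The idea of relating the stable splitting of the top cell of $F$ to vector fields on spheres, by means of quadratic constructions and desuspension, is due to Stolz \cite{St99}. We use it in the language of $\Z/2$-homotopy theory, for which see \cite{Cr80}.

By Lemma \ref{cohomology} we have cell structures
\begin{equation}
P\simeq S^q\cup_\alpha e^n\cup e^{n+q},\qquad L\simeq S^p\cup_\beta e^n\cup e^{n+p}.
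\end{equation}
The class $\alpha\in\pi_{n-1}(S^q)=\pi^s_{p-1}$ is in the stable range, while $\beta\in\pi_{n-1}(S^p)$ is not. Let $x\in H^n(P)$ and $y\in H^n(L)$ be generators. Each of $\{x,y\}$, $\{x,ab\}$ and $\{y,ab\}$ is a basis of $H^n(F)$, so we can choose signs with
\begin{equation} \label{ab}
ab=x+y.
\end{equation}
For degree reasons $b^2=x^2=0$. Hence $bx=-by$ generates $H^{n+q}(F)=H^{n+q}(P)$, and $xy=\pm abx$ generates $H^{2n}(F)$.

For the rest of the paper homotopy and cohomotopy groups are localized at $2$. We use Toda's names \cite{To62} for elements in the homotopy groups of spheres, and $E$ denotes suspension.

\subsection*{Cohomotopy of projective spaces}
Let $\xi$ be the canonical line bundle over $\RP^j$. For a virtual bundle $V$ we write $\pi^V(\RP^j)$ for the group of fiberwise stable maps $S^0\to S^V$ over $\RP^j$, and $R^V(\RP^j)$ for the corresponding group with coefficients in a ring spectrum $R$. The pullback of $\xi$ to $S^j$ is canonically trivial, so the transfer for the double cover gives a class
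\begin{equation}
t=\tr(1)\in\pi^{n\xi-n}(\RP^j),
\end{equation}
which is compatible with restriction to smaller $j$.

Let $2^v$ be the largest power of $2$ dividing $n+1$, and let $r$ be the largest integer with $\phi(r)\leq v$. For $v=1,\ldots,6$ we have $r=1,3,7,8,9,11$, and in general $r\leq2v+1$.

\begin{lemma} \label{thom}
If $t$ maps to zero in $R^{n\xi-n}(\RP^j)$, then there is a class in $R^{(n+1)(\xi-1)}(\RP^{j+1})$ which restricts to $1$ at a point. In particular $t\neq0$ in $\pi^{n\xi-n}(\RP^r)$.
\end{lemma}

\begin{proof}
The Gysin sequence of $\xi$ contains
\[
R^{(n+1)(\xi-1)}(\RP^j)\lar R^0(S^j)\overset{\tr}{\lar}R^{n\xi-n}(\RP^j).
\]
So there is a class on $\RP^j$ which pulls back to $1$ on $S^j$. The double cover is the attaching map of the top cell of $\RP^{j+1}$, and the trivialization of $\xi$ extends over this cell. Hence the class extends.

For the $2$-local sphere this gives a fiberwise stable map $S^{n+1}\to S^{(n+1)\xi}$ of odd degree. By Adams' version of Dold's theorem \cite[I, Theorem 1.1]{AdJ}, an odd multiple of $(n+1)(\xi-1)$ is then zero in the reduced $J$-group of $\RP^{j+1}$. This group is cyclic of order $2^{\phi(j+1)}$, generated by $\xi-1$ \cite{Ad62}, \cite[II]{AdJ}. Thus $\phi(j+1)\leq v$, which means $j<r$.
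\end{proof}

\subsection*{A product formula}
For a based space or a spectrum $Y$, let $Y^{[2]}$ be the fiberwise spectrum $S^j\times_{\Z/2}(Y\sma Y)$ over $\RP^j$. For example, $(S^k)^{[2]}=S^{k+k\xi}$. If $Y$ is a space, the diagonal gives a fiberwise map $\Delta_Y:Y\to Y^{[2]}$. It is natural for maps of spaces, and $\Delta_{Y\sma Y'}=\Delta_Y\sma\Delta_{Y'}$. For $Y=S^k$ it is the Euler class of $k\xi$. This bundle has a nowhere zero section over $\RP^{k-1}$, so over $\RP^{k-1}$ the map $\Delta_Y$ is null for every $k$-fold suspension $Y$.

In particular, over $\RP^{q-1}$ we can choose a factorization of $\Delta_P$ through $P/S^q$. The fiber $P\sma P$ is obtained from $S^{2q}$ by attaching cells of dimension at least $n+q$. So the restriction of our factorization to the bottom cell $S^n$ of $P/S^q$ compresses to a map $S^n\to S^{q+q\xi}$. Doing the same for $L$, we obtain classes
\begin{equation}
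\delta_P\in\pi^{q\xi-p}(\RP^{q-1}),\qquad \delta_L\in\pi^{p\xi-q}(\RP^{p-1}).
\end{equation}

\begin{lemma} \label{desuspend}
If $0<k<q$ and $\alpha$ is a $k$-fold suspension, then $\delta_P$ vanishes on $\RP^{k-1}$. If $0<k<p$ and $\beta$ is a $k$-fold suspension, then $\delta_L$ vanishes on $\RP^{k-1}$.
\end{lemma}

\begin{proof}
We work over $\RP^{k-1}$. In the sequence
\[
[S^n,S^{q+q\xi}]\lar[S^n,P^{[2]}]\lar[S^q\cup_\alpha e^n,P^{[2]}]
\]
the first map is injective because $n+k<n+q$. The second is injective because $q+k<2q$, so that $[S^{q+1},P^{[2]}]=0$. The image of $\delta_P$ is the restriction of $\Delta_P$, which is null since $S^q\cup_\alpha e^n$ is $2$-locally a $k$-fold suspension. The proof for $L$ is the same.
\end{proof}

\begin{proposition} \label{product}
In $\pi^{n\xi-n}(\RP^{p-2})$ we have $\delta_L\delta_P=\pm t$.
\end{proposition}

\begin{proof}
Let $Q$ be the spectrum obtained from $S^n$ by killing the homotopy groups above degree $n+p-2$. The cofiber of $S^n\to Q$ has cells only in dimensions $\geq n+p$. So over $\RP^{p-2}$ the map $[S^{2n},S^{n+n\xi}]\to[S^{2n},Q^{[2]}]$ is an isomorphism, and we can calculate in the target.

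None of $P$, $L$, $F$ and $L\sma P$ has cells in dimensions strictly between $n$ and $n+p$. For each of these spaces, stable maps to $Q$ therefore correspond bijectively to classes in $H^n$. Thus (\ref{ab}) holds as an equation between stable maps $F\to Q$, where $x$ factors through $P$, $y$ factors through $L$, and $ab$ factors through the map of spaces $f:F\to L\sma P$.

The double mapping cylinder gives a cofiber sequence of spectra
\[
S^{2n}\overset{\omega}{\lar}F\lar P\vee L,
\]
and $\omega$ represents a generator of $H_{2n}(F)$. We calculate $(ab)^{[2]}\Delta_F\,\omega$ in two ways.

First, $(x+y)^{[2]}=x^{[2]}+y^{[2]}+\tr(x\sma y)$. By naturality $x^{[2]}\Delta_F$ factors through $P$ and $y^{[2]}\Delta_F$ factors through $L$, so both vanish on $\omega$. The remaining term gives the transfer of the constant class $\langle xy,\omega\rangle=\pm1$, which is $\pm t$.

Second, $f^{[2]}\Delta_F=(\Delta_L\sma\Delta_P)f$, and $\Delta_L\sma\Delta_P$ factors through $(L/S^p)\sma(P/S^q)$. This space is $(2n-1)$-connected with bottom cell $S^n\sma S^n$, and $f\omega$ maps to the bottom cell with degree $\langle yx,\omega\rangle=\pm1$. So the result is $\pm\delta_L\delta_P$.
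\end{proof}

\subsection*{$K$-theory}
When $p$ is large we can show that the two factors vanish in $K$-theory on a large skeleton, simply because they extend to much larger projective spaces. For hypersurfaces, $K$-theory was applied to the multiplicity problem by Fang \cite{Fa99}.

\begin{lemma} \label{Ktheory}
Let $m$ be the even one of $p$ and $q$. If $v\geq2$ and $2^v$ does not divide $m$, then $p<4v+3$.
\end{lemma}

\begin{proof}
Suppose $p\geq4v+3$ and put $k=v+1$, so that $2k\leq p-1$. Let $m'$ be the odd one of $p$ and $q$, and rename the two factors in Proposition \ref{product} as
\[
\delta\in\pi^{m\xi-m'}(\RP^{m-1}),\qquad\delta'\in\pi^{m'\xi-m}(\RP^{m'-1}).
\]
Let $K$ be $2$-adic complex $K$-theory. We recall from \cite{Ad62} that $K^1(\RP^{2k})=0$ and that $\tilde K^0(\RP^j)$ is cyclic of order $2^{\lfloor j/2\rfloor}$, generated by $z=\xi\otimes\C-1$, with $z^2=-2z$ and $\psi^3z=z$. The operation $\psi^3$ multiplies the Thom class of $i(\xi\otimes\C)$ by $(3+z)^i$. Note that $(3+z)z=z$.

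We claim that $\delta$ and $\delta'$ both vanish in $K$-theory on $\RP^{2k-1}$. For $\delta$ this is true already on $\RP^{2k}$, because $m\xi$ is a complex bundle and $m'$ is odd. For $\delta'$ we use that the Thom spectrum of $-m'\xi$ over $\RP^{j-1}$ is that of $-(m'+1)\xi$ over $\RP^j$ with its bottom cell collapsed. Hence
\[
K^{m'\xi-m}(\RP^{j-1})\cong\tilde K^0(\RP^j),
\]
and $\psi^3$ acts on the left hand side as multiplication by $3^{m/2}$. For $j=m'$ the image of $\delta'$ is thus an element of $\Z/2^{(m'-1)/2}$ which is killed by $3^{m/2}-1$. The assumption on $m$ implies that $2^{v+1}$ does not divide $3^{m/2}-1$. So this element is divisible by $2^{(m'-1)/2-v}$, and hence by $2^k$. It therefore restricts to zero in $K^{m'\xi-m}(\RP^{2k-1})\cong\Z/2^k$.

Let $R$ be the ring spectrum given by the homotopy equalizer of $\psi^3$ and the identity on $K$. A class in $R$-cohomology which vanishes in $K$-theory comes from the connecting map $\Sigma^{-1}K\to R$. This is a map of $R$-modules, so the product of two such classes is zero. By Proposition \ref{product}, $t$ vanishes in $R$-cohomology on $\RP^{2k-1}$. Lemma \ref{thom} now gives a $\psi^3$-invariant class in $K^{(n+1)(\xi-1)}(\RP^{2k})$ which restricts to $1$ at a point. It is a unit times the standard Thom class, and $\psi^3$ acts trivially on $K^0(\RP^{2k})$. With $l=(n+1)/2$ it follows that
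\[
3^l=(3+z)^l=3^l+\tfrac12(3^l-1)z.
\]
So $2^k$ divides $(3^l-1)/2$. But for $v\geq2$ the largest power of $2$ dividing this number is $2^v$.
\end{proof}

\subsection*{Reduction to three pairs}
We can now treat all but finitely many cases, and most of the rest follow from Toda's tables.

\begin{theorem} \label{reduction}
Either $2^{\phi(p-1)}$ divides $p+q+1$, or $(p,q)$ is one of $(4,5)$, $(8,9)$ and $(8,11)$.
\end{theorem}

\begin{proof}
Suppose the divisibility fails, so that $1\leq r\leq p-2$. By Lemma \ref{thom} and Proposition \ref{product}, $\delta_L\delta_P\neq0$ on $\RP^r$. By Lemma \ref{desuspend}, $\alpha$ is not an $(r+1)$-fold suspension. Hence
\begin{equation} \label{origin}
q\leq r+s\quad\text{whenever}\quad\pi_{s+p-1}(S^s)\lar\pi^s_{p-1}\ \text{is onto}.
\end{equation}
We can always take $s=p$. If $p=4$ then $r=1$ and $q=5$. If $p=8$ then $r\leq3$ and $q$ is $9$ or $11$.

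For all other $p\geq3$ there is no element of odd Hopf invariant in $\pi_{2p-1}(S^p)$ \cite{Ad60}, and we can take $s=p-1$. So $q-p\leq r-1$, which gives $r\geq3$, $v\geq2$ and $p\geq5$. We show that this is impossible.

The cases $p=5,6$ are excluded by (\ref{origin}) because $\pi_4^s=\pi_5^s=0$. If $p=7$ then $r=3$ and $q=8$, but $n+1=16$ gives $r=8$.

Suppose $9\leq p\leq14$. By \cite[Chapter VII]{To62} the stems $8$ through $13$ are generated by the suspensions of
\[
\bnu_6,\ \varepsilon_3;\qquad \nu_4^3,\ \mu_3,\ \eta_3\varepsilon_4;\qquad \eta_3\mu_4;\qquad \zeta_5,
\]
the last two stems being zero. Taking $s=6$ gives $10\leq q\leq r+6$. So $r\geq7$, $v\geq3$ and $20\leq n+1\leq r+21\leq33$. The value $n+1=32$ has $r=9$ and violates this. Hence $n+1=24$, $r=7$, and $(p,q)$ is $(10,13)$ or $(11,12)$. For these we can take $s=4$, which contradicts (\ref{origin}).

Suppose $p\geq15$. Both $p$ and $q$ differ from $l=(n+1)/2$ by at most $r/2<2^{v-1}$. Since $l$ is an odd multiple of $2^{v-1}$, neither is divisible by $2^v$. So Lemma \ref{Ktheory} gives
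\[
\max(15,\,l-r/2)\leq p\leq4v+2.
\]
This is impossible for $v\leq3$. It is also impossible for $v=4$, where $l\geq24$, for $v=5$ and $l\geq48$, for $v=6$, where $l-r/2>26$, and for $v\geq7$, where $l-r/2>2^{v-1}-v-1$. What remains is $(p,q)=(15,16)$, with $r=9$.

In this case $\pi^s_{14}$ is generated by the suspensions of $\sigma_8^2$ and $\kappa_7$, and $\pi_{30}(S^{15})$ by the double suspensions of $\rho_{13}$ and $\bar\varepsilon_{13}$ \cite[Theorems 10.3 and 10.10]{To62}. By Lemma \ref{desuspend}, $\delta_P$ vanishes on $\RP^7$ and $\delta_L$ vanishes on $\RP^1$. Now $\RP^9$ is the union of two open sets which deform into $\RP^7$ and $\RP^1$. So $\delta_L\delta_P=0$ on $\RP^9$, a contradiction.
\end{proof}

\section{The pairs $(8,9)$ and $(8,11)$} \label{exceptional}
Throughout this section we consider a spherical triple of type $(4;8,q)$ with $q=9$ or $q=11$. In both cases $q=8+r$ and $n=16+r$, where $r=1$ or $r=3$.

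\subsection*{The attaching maps}
For these pairs Proposition \ref{product} does not give a contradiction. Instead it gives information about $\beta$. The Hopf fibration shows that $E:\pi_{i-1}(S^7)\to\pi_i(S^8)$ is injective and that $\pi_i(S^8)=E\pi_{i-1}(S^7)\oplus\sigma_8\circ\pi_i(S^{15})$. So we can write
\begin{equation} \label{beta}
\beta=\sigma_8\circ Eh+E\gamma,\qquad h\in\pi_{14+r}(S^{14}),\quad\gamma\in\pi_{14+r}(S^7).
\end{equation}

\begin{lemma} \label{odd}
If $q=9$ then $h=\eta_{14}$, and if $q=11$ then $h$ is an odd multiple of $\nu_{14}$.
\end{lemma}

\begin{proof}
The restriction of $\delta_L$ to a point is the stable map $S^n\to S^8\sma S^8$ induced by the reduced diagonal of $S^8\cup_\beta e^n$. By \cite[Theorem 5.14]{BoSt} this is, up to sign, the stable class of the Hopf invariant of $\beta$. So it is $\pm h\in\pi_r^s$.

Since $\alpha$ is an $r$-fold suspension, $\delta_P$ vanishes on $\RP^{r-1}$. Its restriction to $\RP^r$ thus comes from $\pi^{q\xi-8}(\RP^r,\RP^{r-1})\cong\pi_0^s$. By Proposition \ref{product}, $t$ is a multiple of the image of $h$ under
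\[
\pi_r^s\cong\pi^{n\xi-n}(\RP^r,\RP^{r-1})\lar\pi^{n\xi-n}(\RP^r).
\]
As $r$ and $n$ are odd, the top cell in the Thom spectrum of $-n\xi$ over $\RP^r$ is attached to the previous one with degree $2$. So this map kills $2\pi_r^s$. Since $t\neq0$ on $\RP^r$, we get $h\notin2\pi_r^s$.
\end{proof}

Let $i_1:S^8\to F$ and $i_2:S^q\to F$ be the homotopy fibers of $F\to P$ and $F\to L$. By Lemma \ref{cohomology} we can orient them so that they project to the bottom cells of $L$ and $P$, respectively.

\begin{lemma} \label{relation}
In $\pi_{n-1}(F)$ we have $i_1\circ\beta=\pm\,i_2\circ\alpha$.
\end{lemma}

\begin{proof}
The pair $(F,S^8\vee S^q)$ is $(n-1)$-connected, so
\[
\pi_n(F,S^8\vee S^q)\cong H_n(F)\cong H_n(L)\oplus H_n(P).
\]
Let $e_L$ and $e_P$ be the basis dual to $y$ and $x$, and consider their boundaries in
\[
\pi_{n-1}(S^8\vee S^q)=\pi_{n-1}(S^8)\oplus\pi_{n-1}(S^q)\oplus\Z_{(2)}\{[\iota_8,\iota_q]\}.
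\]
We find the first two components by mapping to the pairs $(L,S^8)$ and $(P,S^q)$. Up to a fixed sign, the third component is the value of the cup product $ab$, which is $1$ on both classes by (\ref{ab}). So the boundaries are $(\pm\beta,0,c)$ and $(0,\pm\alpha,c)$ with the same $c$. Both map to zero in $F$, and we take the difference.
\end{proof}

\subsection*{The Stiefel manifold $V_{9,3}$}
We need two values of the boundary map of the bundle $V_{8,2}\to V_{9,3}\to S^8$. Use a parallelization of $S^7$ to identify $V_{8,2}$ with $S^7\times S^6$, so that the boundary map becomes
\[
\partial_V:\pi_i(S^8)\lar\pi_{i-1}(S^7)\oplus\pi_{i-1}(S^6).
\]
The following groups are given in \cite[Proposition 5.15 and Theorems 7.1, 7.3 and 7.4]{To62}:
\begin{equation} \label{groups}
\begin{aligned}
\pi_{14}(S^7)&=\Z/8\{\sigma'\},\\
\pi_{14}(S^6)&=\Z/8\{\bnu_6\}\oplus\Z/2\{\varepsilon_6\},\\
\pi_{15}(S^7)&=\Z/2\{\sigma'\eta_{14}\}\oplus\Z/2\{\bnu_7\}\oplus\Z/2\{\varepsilon_7\},\\
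\pi_{17}(S^7)&=\Z/8\{\nu_7\sigma_{10}\}\oplus\Z/2\{\eta_7\mu_8\},\\
\pi_{19}(S^8)&=\Z/8\{\zeta_8\}\oplus\Z/2\{\bnu_8\nu_{16}\}.
\end{aligned}
\end{equation}
Stably $\sigma'$ becomes $2\sigma$, the group $\pi_8^s\cong(\Z/2)^2$ has basis $\bnu,\varepsilon$, and $\eta\sigma=\bnu+\varepsilon$ \cite[Lemmas 5.14 and 6.4]{To62}. From \cite[(7.12)--(7.14)]{To62} we also have
\begin{equation} \label{todarel}
\varepsilon_8\nu_{16}=0,\qquad\eta_8\eta_9\mu_{10}=4\zeta_8.
\end{equation}

\begin{lemma} \label{stiefel}
We have $\partial_V(\iota_8)=(\pm2\iota_7,\eta_6)$ and $\partial_V(\sigma_8)=(k\sigma',\,k'\bnu_6+\varepsilon_6)$, where $k$ and $k'$ are odd.
\end{lemma}

\begin{proof}
The $8$-skeleton of $V_{9,3}$ is $(S^7\vee S^6)\cup e^8$, with attaching map $\partial_V(\iota_8)$. It is equivalent to $\RP^8/\RP^5$, and it is a stable retract of $V_{9,3}$ \cite{Ja76}. The first formula follows because $S^8$ has Euler number $2$ and $Sq^2$ is nonzero on $H^6(\RP^8;\Z/2)$.

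Write $\partial_V(\sigma_8)=(k\sigma',c)$. The first component is the obstruction to a nowhere zero section of $\sigma_8^*TS^8$, so up to sign it stabilizes to the stable cohomotopy Euler class of this bundle. The bundle $TS^8$ is stably trivial with Euler class $2$, and by naturality $2k\sigma=\pm2\sigma$. Hence $k$ is odd.

The class $(k\sigma',c)$ maps to zero in $V_{9,3}$, so it is stably zero in the $8$-skeleton. Thus its stabilization is $(\pm2w,\eta w)$ for some $w\in\pi_7^s=\Z/16\{\sigma\}$. The first component shows that $w$ is an odd multiple of $\sigma$. So $c$ stabilizes to $\eta\sigma=\bnu+\varepsilon$, and $c$ has the stated form by (\ref{groups}).
\end{proof}

\subsection*{Antipodal maps}
Give all spheres the antipodal action and let $W$ be the space of equivariant maps $S^2\to S^8$. Evaluation at the first basis vector is a fibration $W\to S^8$, and we call its fiber $M$. Restricting to a great circle through this vector gives a fibration $\Omega^2S^8\to M\to\Omega S^8$, since an equivariant map on the circle is determined by a half circle and an extension to $S^2$ is determined by a hemisphere.

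The linear isometries define a map $V_{9,3}\to W$ over $S^8$. On fibers this gives a map of fibrations
\begin{equation} \label{comparison}
\begin{array}{ccccc}
S^6 & \lar & S^7\times S^6 & \lar & S^7\\
\downarrow & & \downarrow & & \downarrow\\
\Omega^2S^8 & \lar & M & \lar & \Omega S^8.
\end{array}
\end{equation}
The outer vertical maps are adjoint to maps of degree $\pm1$. With suitable loop coordinates they therefore induce $E^2$ and $E$. We write $j:S^7\to M$ for the restriction of the middle map to the first factor.

\begin{lemma} \label{frames}
If the triple admits an involution, then there is a fibration over $F$ whose pullback along $i_1$ is weakly equivalent over $S^8$ to $W\to S^8$.
\end{lemma}

\begin{proof}
We can replace $F$ by $F'$. Then $F\to P$ is a bundle of $\Z/2$-spaces whose fiber $Z$ is an ENR with a free action, and $Z\simeq S^8$. Consider the space of equivariant maps from $S^2$ to the fibers of $F\to P$. Evaluation at the first basis vector makes it a fibration over $F$. It has the required property once we find an equivariant map $S^8\to Z$ of degree one.

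An equivariant map exists because $Z$ is $7$-connected. The orbit space $\bar Z$ is finite-dimensional, so the Gysin sequence of $Z\to\bar Z$ shows that $H^*(\bar Z;\Z/2)=\Z/2[w]/(w^9)$ and that the transfer $H^8(Z;\Z/2)\to H^8(\bar Z;\Z/2)$ is an isomorphism. Comparing with $S^8\to\RP^8$ we see that our map has odd degree. In particular the involution on $Z$ has degree $-1$, like the antipodal map. Changing the map on a pair of antipodal $8$-cells then changes its degree by any even number we like.
\end{proof}

\begin{theorem} \label{no811}
A spherical triple of type $(4;8,9)$ or $(4;8,11)$ does not admit an involution. In particular, no finite-dimensional compact connected quadrangle has topological parameters $(8,9)$ or $(8,11)$.
\end{theorem}

\begin{proof}
Suppose there is an involution, and let $\partial:\pi_i(F)\to\pi_{i-1}(M)$ be the boundary map of the fibration in Lemma \ref{frames}. Any boundary map satisfies $\partial(u\circ Eu')=\partial(u)\circ u'$. Write $\alpha=E\alpha_0$, and put
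\[
\theta=\partial(i_2)\in\pi_{q-1}(M),\qquad\partial_V(\beta)=(z_1,z_2).
\]
Applying $\partial$ to Lemma \ref{relation}, we find that
\begin{equation} \label{key}
\text{the image of $(z_1,z_2)$ in $\pi_{n-2}(M)$ is $\pm\,\theta\circ\alpha_0$.}
\end{equation}
By (\ref{beta}) and Lemma \ref{stiefel}, and since $S^7$ is an $H$-space,
\begin{equation} \label{components}
z_1=k\sigma'\circ h\pm2\gamma,\qquad z_2=(k'\bnu_6+\varepsilon_6)\circ h+\eta_6\circ\gamma.
\end{equation}

Suppose $q=9$. Then $z_1=\sigma'\eta_{14}$ by Lemma \ref{odd} and (\ref{groups}). We project (\ref{key}) to $\pi_{15}(\Omega S^8)=\pi_{16}(S^8)$. On the left we get $E(\sigma'\eta_{14})$, which is nonzero but stably trivial. On the right we get the composite of an element of $\pi_9(S^8)$ with $\alpha$, which is a multiple of $\sigma_9$. This composite is either $0$ or the stably nontrivial element $\eta_8\sigma_9$. So we have a contradiction.

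Suppose $q=11$. Since $\pi_{10}(\Omega^2S^8)=\pi_{12}(S^8)=0$, the group $\pi_{10}(M)$ injects into $\pi_{10}(\Omega S^8)=E\pi_{10}(S^7)$. Hence $\theta=j\circ\theta_0$ for some $\theta_0\in\pi_{10}(S^7)$. Projecting (\ref{key}) to $\Omega S^8$ and using that $E$ is injective, we get $z_1=\pm\theta_0\circ\alpha_0$. So $j\circ z_1$ is equal to the right hand side of (\ref{key}), and $z_2$ must map to zero in $\pi_{17}(M)$.

Next, $\pi_{19}(S^{15})=0$, so $\pi_{18}(\Omega S^8)=E\pi_{18}(S^7)$. All of this group lifts to $M$ by means of $j$. It follows that $\pi_{17}(\Omega^2S^8)\to\pi_{17}(M)$ is injective, and by (\ref{comparison}) we conclude that
\[
E^2z_2=0\in\pi_{19}(S^8).
\]

On the other hand, $h$ is an odd multiple of $\nu_{14}$ by Lemma \ref{odd}. So (\ref{components}) and (\ref{todarel}) give
\[
E^2z_2=\bnu_8\nu_{16}+\eta_8\circ E^2\gamma.
\]
By (\ref{groups}), $\gamma$ is a combination of $\nu_7\sigma_{10}$ and $\eta_7\mu_8$. Since $\eta_8\nu_9=0$, the last term is $0$ or $4\zeta_8$. Thus $E^2z_2$ has a nonzero component in the summand $\Z/2\{\bnu_8\nu_{16}\}$ of $\pi_{19}(S^8)$, which is again a contradiction.

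The statement about quadrangles follows from Lemma \ref{involution}.
\end{proof}

\begin{remark}
The involution is used only through Lemma \ref{frames}. We do not know whether there is a spherical triple of type $(4;8,11)$ without an involution.
\end{remark}

\subsection*{The list of parameters}
It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the polygon exists. By Theorem \ref{known} and Proposition \ref{no44} we are in one of the listed cases, unless $g=4$, $2\leq p<q$ and $p+q$ is odd. (For $p=1$ the divisibility condition is vacuous.) In that situation Theorems \ref{reduction} and \ref{no811} show that either $(p,q)=(4,5)$ or $2^{\phi(p-1)}$ divides $p+q+1$.

The converse is known. The projective planes over the reals, the complex numbers, the quaternions and the octonions give (1), and the split Cayley hexagons over $\R$ and $\C$ give (3). The pairs $(2,2)$ and $(4,5)$ belong to the Moufang quadrangles of the groups $SO_5(\C)$ and $SO^*(10)$. If $2^{\phi(p-1)}$ divides $p+q+1$, there is a Clifford system with $p+1$ generators on $\R^{2(p+q+1)}$. Ferus, Karcher and M\"unzner \cite{FKM} associate to it an isoparametric hypersurface with multiplicities $(p,q)$, and by Thorbergsson \cite{Th92} this hypersurface is the flag space of a compact quadrangle with the same parameters.
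\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab83} U.~Abresch, \emph{Isoparametric hypersurfaces with four or six distinct principal curvatures}, Math. Ann. \textbf{264} (1983), 283--302.

\bibitem{Ad60} J.~F.~Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem{Ad62} J.~F.~Adams, \emph{Vector fields on spheres}, Ann. of Math. \textbf{75} (1962), 603--632.

\bibitem{AdJ} J.~F.~Adams, \emph{On the groups $J(X)$, I and II}, Topology \textbf{2} (1963), 181--195, and \textbf{3} (1965), 137--171.

\bibitem{BoSt} J.~M.~Boardman and B.~Steer, \emph{On Hopf invariants}, Comment. Math. Helv. \textbf{42} (1967), 180--221.

\bibitem{Cr80} M.~C.~Crabb, \emph{$\Z/2$-homotopy theory}, London Math. Soc. Lecture Note Ser. 44, Cambridge University Press, 1980.

\bibitem{Fa99} F.~Fang, \emph{On the topology of isoparametric hypersurfaces with four distinct principal curvatures}, Proc. Amer. Math. Soc. \textbf{127} (1999), 259--264.

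\bibitem{FKM} D.~Ferus, H.~Karcher and H.~F.~M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

\bibitem{GrHa} K.~Grove and S.~Halperin, \emph{Dupin hypersurfaces, group actions and the double mapping cylinder}, J. Differential Geom. \textbf{26} (1987), 429--459.

\bibitem{GrKn} T.~Grundh\"ofer and N.~Knarr, \emph{Topology in generalized quadrangles}, Topology Appl. \textbf{34} (1990), 139--152.

\bibitem{Ja76} I.~M.~James, \emph{The topology of Stiefel manifolds}, London Math. Soc. Lecture Note Ser. 24, Cambridge University Press, 1976.

\bibitem{Kn90} N.~Knarr, \emph{The nonexistence of certain topological polygons}, Forum Math. \textbf{2} (1990), 603--612.

\bibitem{Kr94} L.~Kramer, \emph{Compact polygons}, Dissertation, Universit\"at T\"ubingen, 1994, arXiv:math/0104064.

\bibitem{Kr02} L.~Kramer, \emph{Homogeneous spaces, Tits buildings, and isoparametric hypersurfaces}, Mem. Amer. Math. Soc. \textbf{158} (2002), no.~752.

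\bibitem{Ma99} E.~Markert, \emph{Isoparametric hypersurfaces and generalized quadrangles}, Diplomarbeit, Universit\"at W\"urzburg, 1999.

\bibitem{Mu81} H.~F.~M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren, II}, Math. Ann. \textbf{256} (1981), 215--232.

\bibitem{St99} S.~Stolz, \emph{Multiplicities of Dupin hypersurfaces}, Invent. Math. \textbf{138} (1999), 253--279.

\bibitem{Ta91} Z.~Tang, \emph{Isoparametric hypersurfaces with four distinct principal curvatures}, Chinese Sci. Bull. \textbf{36} (1991), 1237--1240.

\bibitem{Th92} G.~Thorbergsson, \emph{Clifford algebras and polar planes}, Duke Math. J. \textbf{67} (1992), 627--632.

\bibitem{Ti59} J.~Tits, \emph{Sur la trialit\'e et certains groupes qui s'en d\'eduisent}, Publ. Math. IH\'ES \textbf{2} (1959), 13--60.

\bibitem{To62} H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49, Princeton University Press, 1962.

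\end{thebibliography}

\end{document}
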